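# Proper holomorphic maps between bounded symmetric domains: existence and rigidity for arbitrary rank difference

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω be an irreducible bounded symmetric domain of rank at least two. We determine all bounded symmetric domains Ω′ that receive a proper holomorphic map from Ω. For irreducible Ω′ we also determine exactly when all such maps are of diagonal type, which answers a question of Mok for every pair of irreducible domains. We assume no boundary regularity and no bound on the rank of Ω′, and we include the exceptional domains.

## 1. Introduction

Write $\mathrm I_{p,q}$ ($p\ge q$), $\mathrm{II}_n$, $\mathrm{III}_n$, $\mathrm{IV}_n$, $\mathrm V$, $\mathrm{VI}$ for the irreducible bounded symmetric domains. Their ranks are $q,\lfloor n/2\rfloor,n,2,2,3$. Throughout, **Ω is irreducible of rank at least two**. Since $\mathrm{III}_2\cong\mathrm{IV}_3$, $\mathrm I_{2,2}\cong\mathrm{IV}_4$ and $\mathrm{II}_4\cong \mathrm{IV}_6$, we list the sources as

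$$\mathrm I_{p,q}\ (p\ge3,\ q\ge2),\quad \mathrm{II}_n\ (n\ge5),\quad \mathrm{III}_n\ (n\ge3),\quad \mathrm{IV}_n\ (n\ge3),\quad \mathrm V,\quad \mathrm{VI}.$$

A map $f:\Omega\to\Omega'$ is *split*, or of diagonal type, if $f=\iota\circ(\mathrm{id},h)$, where $h:\Omega\to\Omega''$ is holomorphic and $\iota:\Omega\times\Omega''\to\Omega'$ is a holomorphic totally geodesic embedding. The domain Ω″ may be a point. The basic example is $z\mapsto\operatorname{diag}(z,h(z))$. Split maps are proper and preserve the infinitesimal Kobayashi metric.

There are two basic problems. For which pairs does a proper holomorphic map exist? And, as Mok asked (see [KZ]), must it be split?

### Previous results

- Tsai [Ts] proved that if $\operatorname{rank}\Omega'\le\operatorname{rank}\Omega$, every proper holomorphic map is totally geodesic.
- Kim and Zaitsev [KZ] proved splitting for $\mathrm I_{p,q}\to\mathrm I_{p',q'}$ when $p'<2p-1$, $q'<p$, and the map is smooth near a smooth boundary point. Chan [Ch, Conjecture 1] conjectured that smoothness is unnecessary, and proved splitting for $q'<\min(2q-1,p)$.
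- Kim, Mok and Seo [KMS] treated $\operatorname{rank}\Omega'<2\operatorname{rank}\Omega-1$. In that range they proved splitting for domains of the same type and for III → I. They also proved nonexistence for I → III, II → I and II → III.
- Seo [Se] constructed non-split maps $\mathrm I_{p,q}\to\mathrm I_{2p-1,2q-1}$.
- Nonexistence for special pairs of type I is due to Tu [Tu], Mok [M1] and Ng [Ng]. Chan [Ch, Problem 1] asks whether a proper map $\mathrm I_{p,q}\to\mathrm I_{p',q'}$ can exist with $p'<p$.
- The results of Kim [Ki] and Gao [Ga] for larger rank differences assume boundary regularity and preservation of Shilov boundaries.

### New results

**Theorem A.** *A proper holomorphic map from Ω to a bounded symmetric domain exists if and only if some irreducible factor Ω′ of the target satisfies the corresponding condition below. In that case there is a proper rational embedding.*

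| Ω | $\Omega'=\mathrm I_{p',q'}$ | $\Omega'=\mathrm{II}_{n'}$ | $\Omega'=\mathrm{III}_{n'}$ |
|---|---|---|---|
| $\mathrm I_{p,q}$ | $p'\ge p,\ q'\ge q$ | $n'\ge p+q$ | $n'\ge p+q-1$ |
| $\mathrm{II}_n$ | $q'\ge n-1$ | $n'\ge n$ | $n'\ge 2n-3$ |
| $\mathrm{III}_n$ | $q'\ge n$ | $n'\ge 2n$ | $n'\ge n$ |
| $\mathrm{IV}_n$ | $2q'\ge n$ | $4\lfloor n'/2\rfloor\ge n+2$ | $n'\ge n-1$ |
| V | $q'\ge11$ | $n'\ge22$ | $n'\ge11$ |
| VI | $q'\ge17$ | $n'\ge34$ | $n'\ge17$ |

- *For $\Omega'=\mathrm{IV}_{n'}$: Ω is $\mathrm{IV}_n$ with $n\le n'$.*
- *For $\Omega'=\mathrm V$: Ω is $\mathrm I_{3,2}$, $\mathrm I_{4,2}$, $\mathrm{II}_5$, $\mathrm{IV}_n$ $(n\le8)$ or $\mathrm V$.*
- *For $\Omega'=\mathrm{VI}$: Ω is $\mathrm I_{p,2}$ $(p\le6)$, $\mathrm I_{3,3}$, $\mathrm{II}_5$, $\mathrm{II}_6$, $\mathrm{III}_3$, $\mathrm{IV}_n$ $(n\le18)$, $\mathrm V$ or $\mathrm{VI}$.*

**Theorem B.** *Let Ω′ be irreducible, and suppose that a proper holomorphic map Ω → Ω′ exists. All such maps are split if and only if one of the following holds:*

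- *(a) $\operatorname{rank}\Omega'=\operatorname{rank}\Omega$.*
- *(b) $\Omega=\mathrm I_{p,q}$, $\Omega'=\mathrm I_{p',q'}$, and either $q'<2q-1$, or both $p'<2p-1$ and $q'<p+q-1$.*
- *(c) $\Omega=\mathrm I_{p,q}$, $\Omega'=\mathrm{II}_{n'}$ and $n'<2(p+q)-2$.*
- *(d) $\Omega=\mathrm{II}_n$, $\Omega'=\mathrm{II}_{n'}$ and $n'<2n-2$.*
- *(e) $\Omega=\mathrm{III}_n$ and Ω′ is of type I, II or III, with rank less than $2n-1$.*
- *(f) $\Omega'=\mathrm{VI}$ and Ω is not of type IV.*

*In every other case some proper holomorphic map fails to preserve the Kobayashi metric.*

In case (b) we obtain the form $\operatorname{diag}(z,h(z))$ or $\operatorname{diag}(z^t,h(z))$, up to automorphisms. Thus Theorem B proves Chan's conjecture and gives the optimal range for the Kim–Zaitsev theorem on proper maps. Theorem A answers Chan's problem negatively.

We first show that $f$ induces a rational map between spaces of boundary faces. Its differential intertwines a whole family of complex structures, one for each point of a face. This gives a linear obstruction, which turns out to be the only obstruction to existence. For matrix domains, a Gauss equation shows that nonlinearity of the boundary map forces a second copy of the same linear data to appear in the target.

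Radial limits and rational extension of moduli maps come from Mok–Tsai [MT] and Tsai [Ts]. Section 7 draws on the Gauss equation method of Webster [We], the moduli maps of Ng [Ng], and the orthogonality viewpoint of Gao–Ng [GN].

## 2. Faces and their complex structures

We use the standard structure theory in [Lo], [Sa]. Let $D\subset Z$ be any irreducible bounded symmetric domain, realized as the spectral unit ball of a Jordan triple system. For matrices, $\{x,y,z\}=\frac12(xy^*z+zy^*x)$.

Let $G=\operatorname{Aut}(D)^0$, with Lie algebra $\mathfrak g$ and isotropy group $K$ at $0$. The algebra $\mathfrak g_{\mathbb C}$ consists of vector fields on $Z$ of degree at most two. The group $G_{\mathbb C}$ acts on the compact dual and contains the translations and dilations of $Z$. Let $\mathfrak n_x\subset\mathfrak g_{\mathbb C}$ be the space of fields vanishing to second order at $x$. Conjugation in $\mathfrak g_{\mathbb C}$ is taken with respect to $\mathfrak g$.

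A tripotent $e$ has Peirce spaces $Z_k(e)$, $k=0,1,2$, and defines a *face* $F_e=e+(D\cap Z_0(e))$. The faces, including $F_0=D$, partition $\overline D$. A holomorphic map from a connected manifold into $\overline D$ takes values in a single face.

Let $F=F_e$ with $e\ne0$. The field $\eta=\{z,e,z\}-e$ is the neutral element of an $\mathfrak{sl}_2$-triple. It defines a grading $\mathfrak g=\bigoplus_{k=-2}^2\mathfrak g_k$, and $\mathfrak g_{\ge0}$ is the stabilizer of $F$. Put $\mathfrak u_F=\mathfrak g_2\otimes\mathbb C$ and $\mathfrak u_D=0$.

The $G$-orbit Σ of $F$ is compact and connected, and it is determined by $\dim\mathfrak u_F=\dim Z_2(e)$. It is a maximal totally real submanifold of the flag manifold $Y=G_{\mathbb C}\cdot\mathfrak u_F$. In particular, subsets of Σ of positive measure are Zariski dense in $Y$. We have $T_F\Sigma=\mathfrak g_{-1}\oplus\mathfrak g_{-2}$. The spaces $H_F=\mathfrak g_{-1}$ form an invariant distribution whose Levi bracket is the Lie bracket.

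The fields $\{z,b,z\}-b$, $b\in Z_0(e)$, generate the automorphism algebra $\mathfrak h_F\subset\mathfrak g_0$ of $F$. Put $j_e=2i(z-\{e,e,z\})\in\mathfrak g_0$. Transport it by the group of $\mathfrak h_F$ to obtain $j_x$ for each $x\in F$. Then
$$j_x=j_x^0+c_F,$$
where $j_x^0$ spans the centre of the isotropy algebra $\mathfrak k_x\subset\mathfrak h_F$, and $c_F$ centralizes $\mathfrak h_F$.

**Lemma 2.1.** *Let $x\in F$.*

1. *$\mathfrak n_x\cap\overline{\mathfrak n_x}=\mathfrak u_F$. This also holds for $F=D$.*
2. *$J_x=\operatorname{ad}j_x$ is a complex structure on $H_F$. Its $i$-eigenspace $L_x$ consists of fields vanishing at $x$, and $L_x=\{\xi\in T_FY:[\xi,\mathfrak u_F]\subset\mathfrak n_x\}$.*
3. *$[\xi,J_x\xi]\ne0$ for $0\ne\xi\in H_F$.*

*Proof.* We may take $x=e$. For $e=0$, statement (1) holds because $\overline{\mathfrak n_0}$ consists of the constant fields. For $e\ne0$,
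$$\tfrac12(\eta-ij_e)=(z-e)+\tfrac12\{z-e,e,z-e\}$$
is conjugate under $\exp\mathfrak n_e$ to the Euler field at $e$. On a joint eigenspace where $\operatorname{ad}\eta=k$ and $\operatorname{ad}j_e=il$, both $k+l$ and, by conjugation, $k-l$ therefore lie in $\{-2,0,2\}$. The space $\mathfrak n_e$ is given by $k+l=2$, and the fields vanishing at $e$ by $k+l\ge0$. The raising element $X\in\mathfrak g_2$ acts injectively in negative degrees. These facts give (1) and (2).

The Cartan involution θ is rotation by π. It is the product of $\exp(\frac\pi2\operatorname{ad}j_e)$ and the Weyl element of the $\mathfrak{sl}_2$-triple. Hence $\theta\xi=\pm[X,J_e\xi]$ for $\xi\in\mathfrak g_{-1}$. For the Killing form κ, we get $0\ne\kappa(\xi,\theta\xi)=\pm\kappa(X,[\xi,J_e\xi])$. ∎

From now on, Σ and $Y$ refer to the faces of Ω given by *minimal* tripotents, and we identify Σ with the manifold of these tripotents. Then $H$ is a contact distribution of real rank $2d$, where $d=\dim Z_1(e)$.

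Regard $H_F^{\mathbb C}$ as a module over the operators $J_x$, $x\in F$. The differences $j_x-j_{x'}$ span a nonzero ideal of the simple algebra $\mathfrak h_F$, so they span $\mathfrak h_F$. The standard list of contact gradings gives the following table. In it, $M$ is irreducible, and its *type* is the pair of multiplicities of the eigenvalues $-i,i$ of $J_x$.

| Ω | $\mathfrak h_F$ | $H_F^{\mathbb C}$ | type of $M$ | $d$ |
|---|---|---|---|---|
| $\mathrm I_{p,q}$ | $\mathfrak{su}(p-1,q-1)$ | $M\oplus\overline M$, $M\not\cong\overline M$ | $(p-1,q-1)$ | $p+q-2$ |
| $\mathrm{II}_n$ | $\mathfrak{so}^*(2n-4)$ | $M\oplus M$ | $(n-2,n-2)$ | $2n-4$ |
| $\mathrm{III}_n$ | $\mathfrak{sp}(2n-2,\mathbb R)$ | $M$ | $(n-1,n-1)$ | $n-1$ |
| $\mathrm{IV}_n$ | $\mathfrak{sl}_2(\mathbb R)$ | $M^{n-2}$ | $(1,1)$ | $n-2$ |
| V | $\mathfrak{su}(5,1)$ | $M=\Lambda^3\mathbb C^6$ | $(10,10)$ | $10$ |
| VI | $\mathfrak{so}(10,2)$ | $M$, half-spin | $(16,16)$ | $16$ |

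In the first row $\overline M$ has type $(q-1,p-1)$. In the last four rows $M$ is defined over $\mathbb R$.

For minimal $e$, the line $\mathfrak u_{F_e}$ is spanned by $\{z-e,e,z-e\}$. It lies in $\mathfrak n_x$ exactly when $x\in e+Z_0(e)$. Conversely, this affine space determines the line, since in rank at least two only multiples of $e$ are triple-orthogonal to $Z_0(e)$.

Thus $Y$ parametrizes the *maximal characteristic subspaces* $X_y$, the $G_{\mathbb C}$-translates of the closure of $Z_0(e)$. Those meeting Ω are the closures of the spaces $x+Z_0(e)$ with $x\in\Omega$ and $e\in\Sigma$. They form a connected open set $\mathcal D\subset Y$. We use the following result of Mok and Tsai ([MT, §2]; see also [KMS, §2.1]).

**Extension theorem.** *Every meromorphic function on $\mathcal D$ extends to a rational function on $Y$.*

## 3. The boundary map and its differential

Let Ω′ be irreducible and let $f:\Omega\to\Omega'$ be holomorphic with $f(0)=0$. By the theorems of Fatou, Montel and Fubini, for almost every $e\in\Sigma$ the limit
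$$f(e+z):=\lim_{r\uparrow1}f(re+z)$$
exists locally uniformly in $z\in\Omega\cap Z_0(e)$. It maps $F_e$ into one face of Ω′. In Sections 3 and 4 we assume only that

$$f(F_e)\subset\partial\Omega'\quad\text{for a set of } e \text{ of positive measure.}\tag{P}$$

Proper maps satisfy (P).

**Proposition 3.1.** *There are an orbit Σ′ of boundary faces of Ω′, with flag manifold $Y'$, and a rational map $\varphi:Y\dashrightarrow Y'$ commuting with conjugation, with the following properties. Almost every $F\in\Sigma$ is **good**, meaning that $f$ has boundary values on $F$, that φ is regular at $F$, and that $f(F)$ lies in the face $\varphi(F)\in\Sigma'$. Moreover,*
$$\varphi(y)\subset\mathfrak n'_{f(x)}\tag{1}$$
*whenever φ is regular at $y$ and $x\in X_y$ lies in Ω or in a good face.*

*Proof.* For $y\in\mathcal D$ put
$$A(y)=\bigcap_{x\in X_y\cap\Omega}\mathfrak n'_{f(x)}.$$
The space $\mathfrak n'_w$ is the kernel of the 1-jet map at $w$, whose matrix is polynomial in $w$. Since $X_y\cap\Omega$ is convex, any open piece of it gives the same intersection. So $A(y)$ is locally the common kernel of a family of matrices holomorphic in $y$. It has constant dimension $a$ off a proper analytic subset, and it defines a meromorphic map to a Grassmannian. By the extension theorem, $A$ is rational on $Y$.

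Let $y_e(\zeta)\in Y$ correspond to $\zeta e+Z_0(e)$. The points $y_e(1/2)$ form a dilate of Σ, so almost all of them avoid the exceptional analytic set. For such an $e$, choose $z_1,\dots,z_k\in\Omega\cap Z_0(e)$ for which
$$A_e(\zeta)=\bigcap_i\mathfrak n'_{f(\zeta e+z_i)}$$
has dimension $a$ at $\zeta=1/2$.

The space $A_e(\zeta)$ is the kernel of a matrix of bounded holomorphic functions on the disc. A nonzero minor has nonzero boundary values almost everywhere. Hence $\dim A_e(\zeta)\le a$ for almost every ζ on the circle. By continuity $A_e(\zeta)\supset A(y_e(\zeta))$, so the two are equal. Lemma 2.1(1) and Fubini's theorem now give
$$A(F)\cap\overline{A(F)}=\mathfrak u_{F'}$$
for almost every $F\in\Sigma$, where $F'$ is the face containing $f(F)$.

Define the rational map $\varphi(y)=A(y)\cap\overline{A(\bar y)}$. The generic dimension of this space is positive by (P), and it determines the orbit Σ′ of almost every $F'$. By Zariski density, φ maps into $Y'$.

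For $x\in\Omega$, inclusion (1) holds generically by construction, hence at all regular points by continuity. If $x$ lies in a good face $F_e$, translate both $x$ and $X_y$ by $(r-1)e$, apply (1), and let $r\uparrow1$. ∎

**Proposition 3.2.** *After discarding a null set of good faces, the following hold for every good $F$, with $F'=\varphi(F)$.*

1. *The differential of φ restricts to an injection $\rho:H_F\to H_{F'}$ with $\rho J_x=J_{f(x)}\rho$ for all $x\in F$.*
2. *There is an embedding $\iota:\mathfrak h_F\to\mathfrak h_{F'}$ for which ρ is equivariant and $\iota(\mathfrak k_x)$ fixes $f(x)$ for all $x\in F$.*

*Proof.* Let $x\in F$ and $\xi\in L_x$. The flow of ξ fixes $x$, so (1) holds along the curve $y=\exp(t\xi)F$. Differentiating and using Lemma 2.1(2) gives $d\varphi(L_x)\subset L_{f(x)}$. Since $d\varphi$ is real, it maps $H_F$ to $H_{F'}$ and intertwines the complex structures. By continuity φ preserves the distributions wherever it is regular on Σ. Hence it respects their Levi brackets.

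Suppose $\rho\xi\ne0$ for some ξ. By Lemma 2.1(3), $[\rho\xi,\rho J_x\xi]\ne0$. So the map induced on the line $T_F\Sigma/H_F$ is nonzero. As the bracket on $H_F$ is nondegenerate, ρ is injective.

If instead $\rho=0$ on a set of positive measure, then it vanishes identically. Since $H$ is a contact distribution, φ is then a constant $\mathfrak u_{F'}$. This contradicts (1) and Lemma 2.1(1) at an interior point. The first statement follows.

Let $\mathfrak s\subset\mathfrak h_{F'}\oplus\mathbb Rc_{F'}$ be the Lie algebra generated by the $j_{f(x)}$, $x\in F$. It is stable under the Cartan involution $\exp(\frac\pi2\operatorname{ad}j_{f(x)})$, so it is reductive. Restrict its action to $\rho(H_F)$ and discard the central component. This gives a surjection $\pi:\mathfrak s\to\mathfrak h_F$ with $\pi(j_{f(x)})=j_x^0$.

Therefore $\mathfrak s=\iota(\mathfrak h_F)\oplus\ker\pi$ as a sum of ideals, where $\pi\iota=\mathrm{id}$ and $\iota(\mathfrak h_F)\subset[\mathfrak s,\mathfrak s]\subset\mathfrak h_{F'}$. The map ρ is equivariant by construction. Finally, $\iota(\mathfrak k_x)$ commutes with $j_{f(x)}\in\iota(j_x^0)+\ker\pi$, so it fixes $f(x)$. ∎

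## 4. Matrix targets

Give $E=\mathbb C^p\oplus\mathbb C^q$ the Hermitian form $|x_+|^2-|x_-|^2$. Identify $z\in\mathrm I_{p,q}$ with the negative $q$-plane $W=\{(zv,v)\}$. A face consists of the negative semidefinite $q$-planes with a given radical $N$.

The associated flag manifold consists of flags $N\subset B$ with $\dim N=\operatorname{codim}B$, and conjugation is $(N,B)\mapsto(B^\perp,N^\perp)$. We have
$$\mathfrak u=\operatorname{Hom}(E/B,N),\qquad \mathfrak n_W=\operatorname{Hom}(E/W,W),\qquad H=\operatorname{Hom}(N,N^\perp/N).$$
The operator $J_W$ acts through $N^\perp/N$, by $i$ on $W/N$ and by $-i$ on $W^\perp/N$.

The subdomains $\mathrm{III}_n$ and $\mathrm{II}_n$ of $\mathrm I_{n,n}$ are defined by $\sigma W=W^\perp$, where $\sigma(x_+,x_-)=(\bar x_-,\pm\bar x_+)$. Here $\sigma^2=1$ for type III, $\sigma^2=-1$ for type II, and $\langle\sigma x,\sigma y\rangle=-\overline{\langle x,y\rangle}$.

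When Ω′ has type I, II or III, we apply Section 3 to $f$ as a map into the type I domain, whose Hermitian space we call $E'$. Then $\varphi(y)=(N(y),N(\bar y)^\perp)$, and (1) becomes
$$N(y)\subset f(x)\subset N(\bar y)^\perp.\tag{2}$$

Fix a good $F$ and put $N=N(F)$. For $w\in N$ define $\rho_w:H_F\to N^\perp/N$ by $\rho_w\xi=(\rho\xi)w$. This map intertwines $J_x$ and $J_{f(x)}$.

**Lemma 4.1.** *If $w\neq0$, then $\rho_w$ is injective.*

*Proof.* Write $F=F_e$. Extend $w$ to a local holomorphic section of $N$, and let $w(\zeta)$ be its value at $y_e(\zeta)$. By (2), $w(r)\in f(re)$. The Schwarz lemma gives $\|f(re)\|\le r$, so
$$\langle w(r),w(r)\rangle\le-(1-r^2)\,|w_-(r)|^2.\tag{3}$$
Thus $\langle w'(1),w(1)\rangle\ne0$. The form $\xi\mapsto\langle\xi w,w\rangle$ on $T\Sigma$ is therefore nonzero at $F$, and it vanishes on $H$. For sections ξ, ξ′ of $H$, differentiation gives
$$\langle[\xi,\xi']w,w\rangle=\langle\rho_w\xi,\rho_w\xi'\rangle-\langle\rho_w\xi',\rho_w\xi\rangle.$$
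The left side is nondegenerate because $H$ is a contact distribution. ∎

Let $R\subset N^\perp/N$ be the complex span of the images of all the $\rho_w$. It is a nonzero direct sum of copies of constituents of $H_F^{\mathbb C}$, and
$$N\longrightarrow\operatorname{Hom}_J(H_F^{\mathbb C},R),\quad w\mapsto\rho_w,\quad\text{is injective.}\tag{4}$$

For targets of type II or III, $N$ is σ-invariant, σ commutes with the $J_{f(x)}$, and $\sigma\rho_w=\rho_{\sigma w}$ on $H_F$. So $R$ is σ-invariant. For $\Omega'=\mathrm{II}_{n'}$, the dimension of $N$ is even and $\dim R\le2n'-4$.

## 5. Constructions

The first two constructions are linear sections of Siegel domains. They are related to the realization of homogeneous cones by matrices [Ro] and to Mok's isometric embeddings of balls [M3].

### 5.1. Sections of Siegel domains of the third kind

Fix a minimal tripotent $e$. Normalize the $K$-invariant inner product $(\cdot\,|\,\cdot)$ by $|e|=1$. In an orthonormal basis of $Z_1(e)=\mathbb C^d$, write
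$$2\{z,u,e\}=S(z)\bar u\qquad(z\in Z_0(e)).$$
The matrix $S(z)$ is symmetric and linear in $z$.

We have $\|S(z)\|=\|z\|$. Indeed, let $z=\sum\lambda_ic_i$ be a spectral decomposition. Then $S(z)\overline{S(z)}$ equals $\lambda_i^2$ on the nonzero space $Z_1(e)\cap Z_1(c_i)$, and it vanishes on the remaining Peirce spaces.

For a linear space $\mathcal S$ of symmetric $d\times d$ matrices, put
$$\mathcal U(\mathcal S)=\{(t,u,S)\in\mathbb C\times\mathbb C^d\times\mathcal S:\ \|S\|<1,\ \ 2\operatorname{Re}t>\operatorname{Re}((1+S\tau)^{-1}u\,|\,u)\},$$
where $\tau u=\bar u$.

The partial Cayley transform γ at $e$ maps Ω onto $\mathcal U(\mathcal S_\Omega)$, where $\mathcal S_\Omega=S(Z_0(e))$ [Lo, §10]. If $w_2e$ is the $Z_2(e)$-component of $w$, then γ is birational, holomorphic and injective on $\{w_2\ne1\}$, and has $t=(1+w_2)/(1-w_2)$. Its differential at $0$ multiplies each Peirce component by a constant independent of Ω.

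Matrix multiplication identifies $\mathcal S_\Omega$ as follows:

- For $\mathrm{III}_{d+1}$, it consists of all symmetric matrices.
- For $\mathrm I_{p,q}$, it consists of all $\begin{pmatrix}0&z\\z^t&0\end{pmatrix}$ with $z$ of size $(p-1)\times(q-1)$.
- For $\mathrm{II}_n$, it consists of the same block matrices with $z$ skew of size $n-2$.

An inclusion $\mathcal S\subset\mathcal S'$ makes $\mathcal U(\mathcal S)$ a linear section of $\mathcal U(\mathcal S')$. We obtain proper rational embeddings
$$\Omega\hookrightarrow\mathrm{III}_{d+1},\qquad \mathrm{II}_n\hookrightarrow\mathrm I_{n-1,n-1}.\tag{5}$$

The Kobayashi metric at $0$ is the spectral norm. If Ω has type I, II, V or VI, then $Z_1(e)$ contains a minimal tripotent. In $\mathrm{III}_{d+1}$, a unit vector of $Z_1(e)$ has spectral norm $1/\sqrt2$. So the first map in (5) is not isometric for these types. The second map is not isometric either: for $|u|=1$, the vector $(u,u)\in Z_1(e)$ has spectral norm $\sqrt2$ in the source and $1$ in the target.

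### 5.2. Lorentz cones

The domains $\mathrm{III}_r$, $\mathrm I_{r,r}$, $\mathrm{II}_{2r}$ and VI (with $r=3$) are the tubes over the cones of positive Hermitian $r\times r$ matrices over $\mathbb K=\mathbb R,\mathbb C,\mathbb H,\mathbb O$. The matrix
$$\begin{pmatrix}a&x^*\\x&bI_{r-1}\end{pmatrix}$$
is positive exactly when $b>0$ and $ab>|x|^2$. Restrict $x$ to a real subspace $\mathbb R^{n-2}\subset\mathbb K^{r-1}$ and complexify. This embeds $\mathrm{IV}_n$ properly whenever
$$n\le2+(r-1)\dim_{\mathbb R}\mathbb K.\tag{6}$$

If $n\ge4$ and $r\ge3$, choose the subspace to contain the first two real coordinate vectors. At $i$ times the identity, the tangent vector $a=b=0$, $x=(1,i,0,\dots)$ has spectral norm $2$ in the source and $\sqrt2$ in the target. So this embedding is not isometric.

### 5.3. Whitney maps

The following is a version of Seo's construction [Se]. Write $\gamma(w)=(t,u,S)$ and $\gamma(-w)=(1/t,u',S')$, and set
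$$f(w)=(t+1/t,\ u\oplus u',\ S\oplus S')\in\mathcal U(\mathcal S_\Omega\oplus\mathcal S_\Omega).$$

To see that $f$ is proper, suppose $w^{(k)}\to w\in\partial\Omega$ while $f(w^{(k)})$ converges inside the target. Then $w_2\ne\pm1$, so $\gamma(\pm w)$ are boundary points with $\|S\|,\|S'\|<1$. The remaining defining inequality is therefore an equality at both points. Adding the two equalities gives a contradiction.

Since $f(\zeta e)=f(-\zeta e)$, we have $df_0(e)=0$. We obtain proper non-isometric maps
$$\mathrm I_{p,q}\to\mathrm I_{2p-1,2q-1},\qquad \mathrm{III}_n\to\mathrm{III}_{2n-1}\quad(n\ge2).\tag{7}$$

## 6. Proof of Theorem A

**Sufficiency.** Combine (5) and (6) with the evident inclusions within each series and the following totally geodesic inclusions [Ih]:
$$\mathrm{III}_n\subset\mathrm I_{n,n};\qquad \mathrm I_{p,q}\subset\mathrm{II}_{p+q};\qquad \mathrm I_{4,2},\mathrm{II}_5,\mathrm{IV}_8\subset\mathrm V;\qquad \mathrm I_{6,2},\mathrm{II}_6,\mathrm V\subset\mathrm{VI}.$$

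**Necessity.** Some irreducible component $f:\Omega\to\Omega'$ of a proper map satisfies (P). Fix a good face.

*Target $\mathrm I_{p',q'}$.* The module $N^\perp/N$ has type at most $(p'-1,q'-1)$ and contains a constituent of $H_F^{\mathbb C}$. This gives every row except IV. In that row $R=M^l$, and Lemma 4.1 gives $4l\ge2(n-2)$. Hence $q'-1\ge l\ge(n-2)/2$.

*Target $\mathrm{III}_{n'}$.* Take $0\ne w\in N$ with $\sigma w=w$. Then $\rho_w$ embeds $H_F$ in the real points of $N^\perp/N$. Thus $2d\le2n'-2$, which gives every row.

*Target $\mathrm{II}_{n'}$.* The module $R$ has a quaternionic structure and dimension at most $2n'-4$. For a source of type I it contains $M\oplus\overline M$, and for type II it contains $M$. In the other rows $M$ is real, so $R=M^l$ with $l$ even. For type IV we also have $l\ge(n-2)/2$. These are the stated bounds.

For the remaining targets we use Proposition 3.2(2).

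*Target $\mathrm{IV}_{n'}$.* Here $\mathfrak h_{F'}=\mathfrak{sl}_2(\mathbb R)$, so $\Omega=\mathrm{IV}_n$. Injectivity of ρ gives $n\le n'$.

*Target V.* Here $\mathfrak h_{F'}=\mathfrak{su}(5,1)$, so Ω has rank two. If $\Omega=\mathrm I_{p,2}$ with $p\ge5$, then $p$ is $5$ or $6$. The $\mathfrak h_F$-constituents of $\Lambda^3\mathbb C^6$ then have dimension $10$ or $20$, so none of them is $M$.

If $\Omega=\mathrm{IV}_n$, note that a hyperbolic element of $\mathfrak{su}(5,1)$ has only two nonzero eigenvalues on $\mathbb C^6$. So the nontrivial part of the $\mathfrak{sl}_2$-module $\mathbb C^6$ is irreducible, of dimension $2$ or $3$. Then $\Lambda^3\mathbb C^6$ contains six or zero copies of $M$. Hence $n\le8$.

*Target VI.* Here $\mathfrak h_{F'}$ is $\mathfrak{so}(10,2)$ or $\mathfrak{sl}_2(\mathbb R)$, and in both cases $\dim_{\mathbb R}H_{F'}=32$. So Ω has rank at most three, and $n\le18$ for $\mathrm{IV}_n$.

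For $p\ge7$, the algebra $\mathfrak{su}(p-1,1)$ has no nontrivial real representation of dimension at most $12$. This excludes $\mathrm I_{p,2}$ for $p\ge7$. The only nontrivial irreducible real representation of $\mathfrak{su}(3,2)$ of dimension at most $12$ is $\mathbb C^{3,2}$. Its invariant forms have signature $(6,4)$ or $(4,6)$, so $\mathfrak{su}(3,2)\not\subset\mathfrak{so}(10,2)$. This excludes $\mathrm I_{p,3}$ for $p\ge4$. It also excludes $\mathrm{II}_7$, since $\mathfrak{so}^*(10)\supset\mathfrak{su}(3,2)$. ∎

## 7. A linearity criterion

**Lemma 7.1.** *Let $E_0$ be a nondegenerate Hermitian space of signature $(p_0,q_0)$. Let $\psi:E_0\to\operatorname{Hom}(\mathbb C^s,E')$ be a homogeneous polynomial map with*
$$\langle\psi(x)v,\psi(y)w\rangle=\langle x,y\rangle\,k(x,y)(v,w),$$
*where $k$ is polynomial in $x,\bar y$. Suppose that $a\ne0$ is null and $k(a,a)$ is positive definite. Then $d\psi_a:E_0\otimes\mathbb C^s\to E'$ is injective, and its image is nondegenerate of signature $(sp_0,sq_0)$.*

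*Proof.* Let β be the pulled-back form and let $\delta\ge1$ be the degree of ψ. Differentiation and Euler's identity give
$$\beta(x\otimes v,y\otimes w)=\langle x,y\rangle k(a,a)(v,w)\qquad(x,y\in a^\perp),$$
$$\beta(x\otimes v,a\otimes w)=\delta\langle x,a\rangle k(a,a)(v,w)\qquad(x\in E_0).$$
So $a\otimes\mathbb C^s$ is isotropic and pairs perfectly with $(E_0/a^\perp)\otimes\mathbb C^s$. The form induced on $(a^\perp/\mathbb Ca)\otimes\mathbb C^s$ has signature $(s(p_0-1),s(q_0-1))$. The claim follows. ∎

Now let Ω be $\mathrm I_{p,q}$, with $p,q\ge2$ in either order, or $\mathrm{III}_n$, with $p=q=n\ge3$. Let $E$ be its Hermitian space. Then $Y$ consists of flags $(\ell,B)$ of a line in a hyperplane, with $B=(\sigma\ell)^\perp$ in type III. The faces in Σ correspond to null lines $\mathbb Ca$, with $\sigma a=a$ in type III. Let $f$ be a proper map to a target of type I, II or III.

**Proposition 7.2.** *Let $\nu:E\to\operatorname{Hom}(\mathbb C^m,E')$, $m\ge1$, be a homogeneous polynomial map whose generic value is injective. Let $U$ be the span of the images of all its values. Assume that*

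- *$\operatorname{im}\nu(x)\subset N(\ell,B)$ for $x\in\ell$ and generic $(\ell,B)\in Y$;*
- *$U\cap N(F)=\operatorname{im}\nu(a)$ for almost every face $F$, with null line $\mathbb Ca$.*

*Then one of the following holds.*

1. *There is a linear isometry $L:E\otimes\mathbb C^m\to U$ such that $f(W)=L(W\otimes\mathbb C^m)\oplus h(W)$, with $h(W)\subset U^\perp$.*
2. *For some $s\ge1$, $U$ contains a nondegenerate subspace of signature $(mp+s(p-1),\,mq+s(q-1))$.*

*Suppose also that Ω has type III, Ω′ has type II, and $\sigma\nu(x)=\nu(\sigma x)\sigma_0$ for a quaternionic structure $\sigma_0$ on $\mathbb C^m$. Then $s$ can be taken even.*

*Proof.* For a subspace $P\subset E$, write $P^m=P\otimes\mathbb C^m$.

**Step 1: the tangent space.** By (2) and continuity,
$$\operatorname{im}\nu(x)\subset f(W)\quad(x\in W),\qquad \operatorname{im}\nu(y)\subset f(W)^\perp\quad(y\in W^\perp),\tag{8}$$
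for $W$ in Ω or in a good face. These pairs $(x,y)$ include an open subset of the irreducible hypersurface $\langle x,y\rangle=0$ in $E\times\overline E$. Hence
$$\langle\nu(x)v,\nu(y)w\rangle=\langle x,y\rangle k(x,y)(v,w)\tag{9}$$
for a polynomial $k$.

Consider a good face $F$, with null line $\mathbb Ca$, at which $\nu(a)$ is injective and the second assumption holds. Estimate (3) shows that $k(a,a)>0$. By Lemma 7.1, $d\nu_a$ is injective and $T=d\nu_a(E^m)$ is nondegenerate of signature $(mp,mq)$.

**Step 2: the Gauss equation.** Let $\alpha(x,y)v$ be the component of $d^2\nu_a(x,y)v$ in $U\cap T^\perp$. Euler's identity gives $\alpha(a,\cdot)=0$. We regard α as a symmetric bilinear map on $E_0=a^\perp/\mathbb Ca$.

Let $W\in F$. By (8), $d\nu_a(W^m)\subset f(W)$ and $d\nu_a((W^\perp)^m)\subset f(W)^\perp$. By dimension, each of these two spaces is the orthogonal space of the other in $T$.

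For $x\in W$, the vector $d^2\nu_a(x,x)v$ lies in $f(W)$. Its $T$-component is therefore orthogonal to the second space, so it lies in the first. It follows that
$$\alpha(x,x)v\in f(W)\cap U\cap T^\perp.$$
This space is negative definite, because the radical $N(F)$ of $f(W)$ meets $U$ inside $T$. Likewise, for $y\in W^\perp$, the vector $\alpha(y,y)w$ lies in the positive definite space $f(W)^\perp\cap U\cap T^\perp$.

Let $W$ vary in $F$. As in Step 1, we obtain on $E_0$ an identity
$$\langle\alpha(x,x)v,\alpha(y,y)w\rangle=\langle x,y\rangle Q(x,y)(v,w),\tag{10}$$
where $Q$ is sesquilinear in $(x,y)$. Every negative vector of $E_0$ lies in some $W/\mathbb Ca$, and every positive vector lies in some $W^\perp/\mathbb Ca$. Hence $Q(x,x)\ge0$ for all $x$. Moreover, $Q(x,x)(v,v)>0$ whenever $x$ is negative and $\alpha(x,x)v\ne0$.

**Step 3: suppose $\alpha\ne0$ on $E_0$ at some such face.** For some $v$, the semidefinite form $x\mapsto Q(x,x)(v,v)$ is nonzero. Null vectors span $E_0$, so $Q(b,b)\ne0$ for some null $b$. In type III we may take $\sigma b=b$, since such vectors are null and span $E_0$.

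Let $s$ be the rank of $Q(b,b)$. Apply Lemma 7.1 at $b$ to $x\mapsto\alpha(x,x)$, restricted to an $s$-dimensional subspace on which $Q(b,b)$ is definite. This gives a nondegenerate subspace of $U\cap T^\perp$ of signature $(s(p-1),s(q-1))$, so alternative 2 holds.

Under the last hypothesis of the proposition, (10) gives $Q(\sigma x,\sigma x)(\sigma_0v,\sigma_0v)=Q(x,x)(v,v)$. The kernel of $Q(b,b)$ is then $\sigma_0$-invariant, and $s$ is even.

**Step 4: suppose $\alpha=0$ on $E_0$ at almost every face.** We claim that whenever $d\nu_a$ is injective, for $a$ not necessarily null, and $P$ is a 2-plane containing $a$,
$$\operatorname{im}\nu(x)\subset d\nu_a(P^m)\qquad(x\in P).\tag{11}$$

First take $a$ as in Step 1 and $P=\operatorname{span}(a,x)$ with $x\in a^\perp$. Then $a\in P\cap P^\perp$. By (9), both $d\nu_a(P^m)$ and $d^2\nu_a(x,x)v$ are orthogonal to $d\nu_a((P^\perp)^m)$. They lie in $T$, so
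$$\operatorname{rank}\big(\nu(a),\,d\nu_a(x),\,d^2\nu_a(x,x)\big)\le2m.$$
By Zariski density this holds for all $(\ell,B)\in Y$, $a\in\ell$ and $x\in B$.

Along $a+tx$, the span of ν and its first derivative is consequently constant where it has dimension $2m$. This proves (11) in type I. In type III it proves (11) for planes isotropic for the symplectic form $\langle x,\sigma y\rangle$.

In type III, a generic hyperplane $(\sigma a')^\perp$ is a union of isotropic planes through a generic point $a'$. So the values of ν on it span at most $(2n-1)m$ dimensions. By semicontinuity this holds for every hyperplane $B$. If $a\in B$ and $d\nu_a$ is injective, that span must be $d\nu_a(B^m)$. Intersecting over all $B\supset P$ proves (11).

**Step 5: linearity.** Fix $a$ with $d\nu_a$ injective, and use $d\nu_a$ to identify its image with $E^m$. For generic $x$, the space $\operatorname{im}\nu(x)$ meets $a\otimes\mathbb C^m$ trivially, as the first-order expansion at $a$ shows. By (11),
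$$\operatorname{im}\nu(x)=\{x\otimes v+a\otimes g(x)v:\ v\in\mathbb C^m\}$$
for a rational matrix function $g$.

On a generic 2-plane $P$, these spaces span only $2m$ dimensions, by (11) applied at a point of $P$. Their span projects onto $P^m$ modulo $a\otimes\mathbb C^m$, hence isomorphically. So $g$ is linear on $P$, and therefore linear on $E$.

Put $L(x\otimes v)=x\otimes v+a\otimes g(x)v$. By (9), $L$ pulls back the form of $E'$ to $\langle x,y\rangle k_0(v,w)$ for a constant $k_0$. By (8), $k_0>0$. After a change of basis in $\mathbb C^m$, the map $L$ is an isometry, and (8) gives alternative 1. ∎

## 8. Proof of Theorem B

### Non-isometric maps outside (a)–(f)

A map that strictly decreases the Kobayashi length of some vector still does so after composition with any holomorphic map. We may therefore compose the maps of Section 5 with inclusions. By Theorem A, the following cases are exhaustive.

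- **Source $\mathrm I_{p,q}$.** For targets of type III, use (5). For targets of types I and II, use (7), the map $\mathrm I_{p,q}\to\mathrm{III}_{p+q-1}\subset\mathrm I_{p+q-1,p+q-1}$, and the inclusions $\mathrm I_{a,b}\subset\mathrm{II}_{a+b}$.
- **Source $\mathrm{II}_n$.** Use (5) and $\mathrm I_{n-1,n-1}\subset\mathrm{II}_{2n-2}$.
- **Source $\mathrm{III}_n$.** Use (7).
- **Source $\mathrm{IV}_n$, target of rank at least three.** For $n\ge4$ use §5.2. For $n=3$ use the map $\mathrm{III}_2\to\mathrm{III}_3$ of (7).
- **Source V or VI, classical target.** Use (5).

### Splitting in cases (a)–(f)

Case (a) is Tsai's theorem.

**Case (b).** The hypothesis says that $E'$ has no nondegenerate subspace of signature
$$(2p-1,2q-1),\quad (p+q-1,p+q-1)\quad\text{or}\quad(2q-1,2p-1).$$
So $R$ cannot have two constituents. By (4), $\dim N=1$, and $\rho_w$ kills $M$ or $\overline M$.

These two submodules are the tangent spaces to the fibres of the two projections of $Y=\{(\ell,B)\}$. One alternative holds on a set of positive measure, hence identically. After precomposing with transposition if necessary, $N(\ell,B)$ depends only on $\ell$. It is then spanned by a homogeneous polynomial ν. Apply Proposition 7.2 with $m=1$. Alternative 2 is excluded, and alternative 1 is the block form.

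**Case (e).** Here $Y=\mathbb P(E)$. Let ν be a polynomial frame of $N$, with columns of a common degree. For a type II target, take the columns in pairs $\nu_i(x)$, $\sigma\nu_i(\sigma x)$, so that $m$ and $s$ are even. For each target type, alternative 2 would give $\operatorname{rank}\Omega'\ge2n-1$. So alternative 1 holds. For targets of types II and III, the space $U$ is σ-invariant, so the splitting takes place within Ω′.

**Case (c).** The module $R$ is σ-invariant and $\dim R<4(p+q-2)$. Thus $R=M\oplus\overline M$. By (4), $\dim N=2$, and the vectors $w$ with $\rho_w(\overline M)=0$ form a line $N_1$. We have $N=N_1\oplus\sigma N_1$.

Let $\partial_i$ be coordinate derivatives along the fibres of $(\ell,B)\mapsto\ell$, whose tangent space is $\overline M$. The line $N_1$ is the kernel of differentiation along these fibres modulo $N$, so it is rational on $Y$. Choose a local holomorphic frame $w_1,w_2$ of $N$ with $w_1\in N_1$, and write
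$$\partial_iw_1=a_iw_1+b_iw_2.$$
Equality of mixed derivatives gives $b_i\partial_jw_2\equiv b_j\partial_iw_2\pmod N$. The vectors $\partial_jw_2$ are independent modulo $N$, because $\overline M$ is irreducible. Hence all $b_i$ vanish. So $N_1$ depends only on $\ell$, and it is spanned by a homogeneous polynomial ν.

The polynomial $\langle\nu(x),\sigma\nu(x')\rangle$ vanishes whenever $x,x'$ lie in a common $W\in\Omega$, by (2). Since $q\ge2$, such pairs include an open set. Therefore $U\perp\sigma U$. For generic $a$, the vector $\nu(a)$ is not orthogonal to $U$, so $\sigma\nu(a)\notin U$. Thus $U\cap N=N_1$ almost everywhere, and Proposition 7.2 applies.

Alternative 2 would give two orthogonal nondegenerate subspaces of $E'$, each of dimension at least $2(p+q)-2$. This contradicts the bound on $n'$. Hence
$$f(W)=LW\oplus\sigma L(W^\perp)\oplus h(W),\qquad h(W)\subset(U\oplus\sigma U)^\perp,\tag{12}$$
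and $f$ is split.

**Case (d).** Since $\dim R\le2n'-4<2(2n-4)$, we have $R=M$. By (4), $\dim N=2$. Let $T(F)\subset E'$ be the span of $N(F)$ and its first derivatives along Σ. As $H$ has corank one,
$$\dim T(F)\le2\dim N+\dim R=2n.$$

Let $\Omega_1=\mathrm I_{\lceil n/2\rceil,\lfloor n/2\rfloor}\subset\mathrm{II}_n$, with minimal tripotents $\Sigma_1\subset\Sigma$. For each $k\in K$, case (c) puts $f|_{k\Omega_1}$ in the form (12). Let $T_k=U\oplus\sigma U$ be the corresponding nondegenerate space, of dimension $2n$.

For almost every $k$, almost every face $F$ in $k\Sigma_1$ is good for $f$. At these faces $N=L\ell\oplus\sigma L\ell$, since $\dim N=2$. Differentiating along $k\Sigma_1$ gives $T(F)\supset T_k$, hence equality. By continuity, the differential of the rational map $T$ kills the tangent spaces of every $k\Sigma_1$.

These spaces span $T_e\Sigma=i\mathbb Re\oplus Z_1(e)$, because the stabilizer of $e$ acts irreducibly on $Z_1(e)=\mathbb C^2\otimes\mathbb C^{n-2}$. So $T$ is constant.

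The domains $k\Omega_1$ cover Ω. By continuity, $f=f_1\oplus h$ with respect to $T\oplus T^\perp$. The map $f_1:\mathrm{II}_n\to\mathrm{II}_n$ preserves Kobayashi distance from the origin, so it is proper. By Tsai's theorem it is totally geodesic.

**Case (f).** By (a), we may assume that Ω is $\mathrm I_{p,2}$, $\mathrm{II}_5$ or V. We show that $f$ is totally geodesic.

First let $\Omega=\mathrm I_{3,2}$. At a good face, Proposition 3.2 embeds $\mathfrak{su}(2,1)$ in $\mathfrak h_{F'}$. So $F'\cong\mathrm{IV}_{10}$, the space of negative 2-planes in $\mathbb R^{10,2}$.

The nontrivial irreducible real representations of $\mathfrak{su}(2,1)$ of dimension at most $12$ have signatures $(4,2)$, $(4,4)$ and $(8,4)$, up to order. Therefore $\mathbb R^{10,2}=\mathbb C^{2,1}\oplus\mathbb R^6$, with trivial action on $\mathbb R^6$. A point $x\in F$ is a negative line in $\mathbb C^{2,1}$. Its underlying real plane is the only negative plane fixed by $\mathfrak k_x$, so it equals $f(x)$.

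Thus $f|_F$ is the restriction of a linear embedding of $\mathbb P^2$ in the quadric $Q^{10}$. It maps complex geodesics isometrically onto minimal discs.

For a minimal tripotent $c\in Z_0(e)$, expand
$$f(\zeta e+sc)=\sum_k b_k(\zeta)s^k.$$
Minimal discs are round discs in affine lines of rank-one direction, and their isometric parametrizations are Möbius maps. So for almost every $e$, the boundary values of the bounded holomorphic functions $b_k$ satisfy, almost everywhere,
$$\operatorname{rank}b_1\le1,\qquad b_j\otimes b_{k+1}=b_{j+1}\otimes b_k\quad(j,k\ge1).$$
These relations are polynomial, so they hold at $\zeta=0$ as well. They give $f(sc)=s(1-\lambda s)^{-1}b_1(0)$ for some λ. Properness forces $\lambda=0$ and $\|b_1(0)\|=1$. By continuity and homogeneity, $f$ maps every minimal disc isometrically onto a minimal disc.

In the other sources, every minimal disc is a minimal disc of a totally geodesic copy of $\mathrm I_{3,2}$, so the same conclusion holds. Normalize the Bergman metrics to agree on minimal discs. Then the pulled-back metric equals that of Ω on all rank-one vectors. These form an irreducible complex cone spanning the tangent space, so polarization shows that $f$ is a holomorphic isometry. A holomorphic isometry from an irreducible bounded symmetric domain of rank at least two into a bounded symmetric domain is totally geodesic [M2, Theorem 1.3.2]. ∎

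## References

- [Ch] S. T. Chan, *Rigidity of proper holomorphic maps between type-I irreducible bounded symmetric domains*, Int. Math. Res. Not. (2022); arXiv:2009.12803.
- [Ga] Y. Gao, *A high-rank gap theorem for type-I bounded symmetric domains*, arXiv:2609.06348.
- [GN] Y. Gao and S.-C. Ng, *Local orthogonal maps and rigidity of holomorphic mappings between real hyperquadrics*, preprint (2021).
- [Ih] S. Ihara, *Holomorphic imbeddings of symmetric domains*, J. Math. Soc. Japan 19 (1967), 261–302.
- [Ki] S.-Y. Kim, *Rationality of proper holomorphic maps between bounded symmetric domains of the first kind*, arXiv:2305.01875.
- [KMS] S.-Y. Kim, N. Mok and A. Seo, *Proper holomorphic maps between bounded symmetric domains with small rank differences*, J. Differential Geom. 131 (2025), 551–631.
- [KZ] S.-Y. Kim and D. Zaitsev, *Rigidity of proper holomorphic maps between bounded symmetric domains*, Math. Ann. 362 (2015); arXiv:1403.6525.
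- [Lo] O. Loos, *Bounded Symmetric Domains and Jordan Pairs*, University of California, Irvine, 1977.
- [M1] N. Mok, *Nonexistence of proper holomorphic maps between certain classical bounded symmetric domains*, Chin. Ann. Math. Ser. B 29 (2008), 135–146.
- [M2] N. Mok, *Extension of germs of holomorphic isometries up to normalizing constants with respect to the Bergman metric*, J. Eur. Math. Soc. 14 (2012), 1617–1656.
- [M3] N. Mok, *Holomorphic isometries of the complex unit ball into irreducible bounded symmetric domains*, Proc. Amer. Math. Soc. 144 (2016), 4515–4525.
- [MT] N. Mok and I-H. Tsai, *Rigidity of convex realizations of irreducible bounded symmetric domains of rank ≥ 2*, J. Reine Angew. Math. 431 (1992), 91–122.
- [Ng] S.-C. Ng, *Holomorphic double fibration and the mapping problems of classical domains*, Int. Math. Res. Not. (2015).
- [Ro] O. S. Rothaus, *The construction of homogeneous convex cones*, Ann. of Math. 83 (1966), 358–376.
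- [Sa] I. Satake, *Algebraic Structures of Symmetric Domains*, Princeton University Press, 1980.
- [Se] A. Seo, *New examples of proper holomorphic maps among symmetric domains*, Michigan Math. J. 64 (2015); arXiv:1501.03904.
- [Ts] I-H. Tsai, *Rigidity of proper holomorphic maps between symmetric domains*, J. Differential Geom. 37 (1993), 123–160.
- [Tu] Z. Tu, *Rigidity of proper holomorphic mappings between nonequidimensional bounded symmetric domains*, Math. Z. 240 (2002), 13–35.
- [We] S. M. Webster, *The rigidity of C-R hypersurfaces in a sphere*, Indiana Univ. Math. J. 28 (1979), 405–416.
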